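# The Topology of Noisy Samples from Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sample $n$ points from a closed $m$-dimensional manifold $\mathcal M\subset\mathbb R^D$, and add to each an independent $N(0,\sigma^2I_D)$ error. We determine, up to constants depending only on $m$, how large $n$ must be for the topology of $\mathcal M$ to be recoverable. If $\tau$ is the reach and $V$ is the effective number of patches of size $\tau$, the answer is
$$n\asymp V\log V\,\big(1+\sigma^4D/\tau^4\big),$$
provided that $\sigma\le c\tau/\sqrt{\log V}$. This proviso does not involve $D$, and its order is optimal: when $D\gtrsim\log V$ and $\sigma\sqrt{\log V}/\tau\to\infty$, no polynomial number of samples suffices. By contrast, in high dimensions the union of balls around the raw data has a sharp breakdown point at $\sigma\sqrt D=\tau/\sqrt2$.

*AMS classification:* 60D05, 62R40, 62C20, 55U10.

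*Keywords:* manifold learning, Betti numbers, Gaussian noise, sample complexity.

## 1. Introduction

A central problem of topological data analysis is to infer the shape of an unknown manifold from a random sample. When the points lie exactly on the manifold, the problem is well understood. Niyogi, Smale and Weinberger [16] showed that a union of balls around a dense sample has the correct homotopy type. Bobrowski and Mukherjee [5] proved almost sure recovery of the Betti numbers at radii with $nr^m\ge C\log n$, and Bobrowski [4] found the sharp thresholds on the flat torus. The ambient dimension plays no role in these results.

Measured data, however, have errors in each of their $D$ coordinates. Errors of size $\sigma$ move a point by about $\sigma\sqrt D$, which may far exceed the size of the manifold. In this paper we ask how much noise can be tolerated, and at what cost in samples. The answer splits into three ranges.

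- In the **low-noise range**, $\sigma\sqrt D<\tau/\sqrt2$, the union of balls around the raw data recovers $\mathcal M$. The constant is sharp (Theorem 4.1).
- In the **moderate-noise range**, $\sigma\sqrt{\log V}\le c\tau$, the homotopy type is recoverable in every ambient dimension. The optimal sample size is the noiseless one multiplied by $1+\sigma^4D/\tau^4$. This is our main result (Theorem 4.2).
- In the **high-noise range**, $\sigma\sqrt{\log V}\gg\tau$, every method needs a number of samples superpolynomial in $V$, once $D\gtrsim\log V$ (Theorem 4.4).

The difficulty in the second range is that an observed squared distance has a random error of order $\sigma^2\sqrt D$. Once this exceeds $\tau^2$, distances no longer reveal which points are neighbors. Nor is a small average error enough, since missing a single patch can change the homology. Our estimator locates every patch by refining a list of centers from coarse scales to fine ones. It uses only comparisons in which the dominant error cancels.

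Recovery of homology under Gaussian noise was studied in [17] and [1], with $\sigma\sqrt D$ at most a small multiple of $\tau$. The latter paper also treats general noise by deconvolution, with constants depending on $D$. The noiseless lower bound of order $V\log V$ is due to [2]. The manifold fitting methods of [10, 11] allow larger noise, but do not identify the optimal sample size. The failure of persistent homology under high-dimensional noise is examined in [7, 13]. To our knowledge, no earlier result is sharp jointly in $V$, $\sigma$ and $D$.

Our rate has a counterpart in the clustering of Gaussian mixtures [3, 8], and the barrier $\sqrt{\log V}$ has one in [18]. The lower bounds below adapt the second moment and moment matching ideas of that literature. The upper bound cannot rely on separated clusters, which a manifold does not have. It uses the device of splitting a Gaussian observation into independent copies, known as data fission [15].

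Section 2 collects the topological background, and Section 3 defines the model. The results are stated in Section 4 and proved in Section 5.

## 2. Topological Ingredients

For a finite set $\mathcal P$ in a Euclidean space, let $d_{\mathcal P}$ be the distance function from $\mathcal P$, and let $\mathcal U(\mathcal P,r)=\{d_{\mathcal P}\le r\}$. We write $\beta_k$ for the $k$-th Betti number and $\simeq$ for homotopy equivalence.

### 2.1 Reach

A closed smooth submanifold $\mathcal M$ has *reach* at least $\tau$ if every point at distance less than $\tau$ from it has a unique nearest point in it. We use three standard facts, stated for $\tau=1$.

**(R1)** If $p,y\in\mathcal M$ and $\nu$ is a unit normal at $p$, then $\langle y-p,\nu\rangle\le|y-p|^2/2$ [9].

**(R2)** If $p\in\mathcal M$ and $\epsilon\le1/4$, then $\mathrm{Vol}(\mathcal M\cap B_\epsilon(p))\ge c_m\epsilon^m$ [16, Lemma 5.3].

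**(R3)** If $r<\sqrt{3/5}$ and $\mathcal P\subset\mathcal M$ is $(r/2)$-dense in $\mathcal M$, then the union of the open $r$-balls around $\mathcal P$ deformation retracts to $\mathcal M$ [16, Proposition 3.1].

### 2.2 Critical Points and Morse Theory

A point $c$ is *critical* for $d_{\mathcal P}$ if it lies in the convex hull of its nearest points in $\mathcal P$. If $[a,b]\subset(0,\infty)$ contains no critical value, then the inclusion $\mathcal U(\mathcal P,a)\subset\mathcal U(\mathcal P,b)$ is a homotopy equivalence [12, 6]. At radii inside such an interval, open and closed balls give the same homotopy type.

### 2.3 Čech Complexes and the Nerve Lemma

The space $\mathcal U(\mathcal P,r)$ is homotopy equivalent to the Čech complex, whose simplices are the subsets of $\mathcal P$ contained in a ball of radius $r$. The smallest ball containing $\{x_i\}$ has squared radius
$$\max_w\ \tfrac12\sum_{i,l}w_iw_l|x_i-x_l|^2,\tag{2.1}$$
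where $w$ ranges over probability vectors.

## 3. Model Specification and Relevant Definitions

Let $\mathcal M\subset\mathbb R^D$ be a closed smooth $m$-dimensional submanifold, not necessarily connected. Let $f$ be a probability density on it with respect to volume. We observe $\mathcal X_n=\{X_1,\dots,X_n\}$, where
$$X_i=Z_i+\sigma\xi_i,\qquad Z_i\sim f,\quad \xi_i\sim N(0,I_D),$$
and all these variables are independent.

Let $\mathfrak M(\tau,V)$ be the class of pairs $(\mathcal M,f)$ with
$$\mathrm{reach}(\mathcal M)\ge\tau,\qquad f\ge\frac1{V\tau^m}.$$
For a uniform density one may take $V=\mathrm{Vol}(\mathcal M)/\tau^m$. Nothing is assumed about the diameter or the linear span of $\mathcal M$.

An *estimator* is a possibly randomized map from samples to finite simplicial complexes. It may depend on $m,\tau,V,\sigma$ and $D$. The *sample complexity* $n^*$ is the least $n$ for which some estimator outputs a complex homotopy equivalent to $\mathcal M$ with probability at least $3/4$, for every $(\mathcal M,f)\in\mathfrak M(\tau,V)$.

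## 4. Results

### 4.1 The Low-Noise Range

We start with the usual estimator, applied directly to the data. For $0\le s<1/\sqrt2$, define the open interval
$$I_s=\Big(\tfrac12+s^2-\tfrac12\sqrt{1-2s^2},\ \ \tfrac12+s^2+\tfrac12\sqrt{1-2s^2}\Big).$$

**Theorem 4.1 (Breakdown of the union of balls).** *Fix $(\mathcal M,f)$ with reach at least $\tau$ and $\inf f>0$, and regard $\mathcal M$ as a subset of $\mathbb R^D$ for all large $D$. Suppose that $n\to\infty$, $\log n=o(D)$ and $\sigma\sqrt D\to s\tau$.*

1. *If $s<1/\sqrt2$ and $r^2/\tau^2\in I_s$, then $\mathbb P(\mathcal U(\mathcal X_n,r)\simeq\mathcal M)\to1$.*
2. *Let $m\ge2$, and let $\mathcal M\subset\mathbb R^{m+1}$ consist of two spheres of radius $\tau$ whose centers are $4\tau$ apart. If $s>1/\sqrt2$, then with probability tending to one there is no $r$ for which $\mathcal U(\mathcal X_n,r)$ has the Betti numbers of $\mathcal M$.*

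### 4.2 The Moderate-Noise Range

The breakdown in Theorem 4.1 is a property of that estimator. The data remain informative far beyond it.

**Theorem 4.2 (Sample complexity).** *There are $c,C,V_0>0$, depending only on $m$, such that if $V\ge V_0$, $D\ge2m+2$ and $\sigma^2\log V\le c\tau^2$, then*
$$c\,V\log V\Big(1+\frac{\sigma^4D}{\tau^4}\Big)\ \le\ n^*\ \le\ C\,V\log V\Big(1+\frac{\sigma^4D}{\tau^4}\Big).$$
*The upper bound is attained, with error probability at most $C/V$, by a union of balls around denoised centers. The lower bound holds even for estimating $\beta_0$.*

In particular, noise costs only a constant factor up to $\sigma\asymp\tau D^{-1/4}$, within the stated range. Beyond that point the cost is linear in $D$. A majority vote over disjoint batches makes the error probability for the Betti numbers exponentially small in the number of batches, and so gives almost sure recovery.

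Our estimator searches over subsets of the sample and is not computationally efficient. The next statement is evidence that this may be unavoidable. It concerns the distributions $\mathbb P_0,\mathbb P_1$ used for the lower bound in Section 5.3, which correspond to one sphere and to three spheres.

**Proposition 4.3 (Low-degree barrier).** *In the setting of Theorem 4.2, suppose that $n\le cV^2\sigma^4D/\tau^4$. Then every polynomial $F$ in the data of degree at most $c\sigma^4D/\tau^4$ satisfies $|\mathbb E_1F-\mathbb E_0F|\le(\mathrm{Var}_0F)^{1/2}$.*

### 4.3 The High-Noise Range

**Theorem 4.4 (Noise barrier).** *There are $c,C,V_0>0$, depending only on $m$, such that if $V\ge V_0$, $D\ge4\log V+m+1$ and $A:=\sigma^2\log V/\tau^2\ge C$, then*
$$n^*\ge V^{c\log A}.$$
*This holds even for estimating $\beta_0$.*

We do not determine $n^*$ for the constant values of $A$ lying between the ranges of Theorems 4.2 and 4.4. All our lower bounds use disconnected manifolds, as does [2].

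## 5. Proofs

### 5.1 Some Notation and Elementary Considerations

By scaling we take $\tau=1$, and we write $\ell=\log V$. Constants $c,C$ may change from line to line. The probabilistic tools are collected in the Appendix.

Both positive results rest on the following deterministic lemma.

**Lemma 5.1.** *Let $0\le s<1/\sqrt2$ and $r^2\in I_s$. There is $\eta=\eta(s,r)>0$ with the following property. Let $\mathcal M$ have reach at least $1$, and let $y_1,\dots,y_N\in\mathcal M$ be $\eta$-dense in $\mathcal M$. If points $x_1,\dots,x_N$ of a Euclidean space satisfy*
$$\big|\,|x_i-x_j|^2-|y_i-y_j|^2-2s^2\big|\le\eta\,(1+|y_i-y_j|^2),\qquad i\ne j,\tag{5.1}$$
*then $\mathcal U(\{x_i\},r)\simeq\mathcal M$.*

*Proof.* We first show that no squared critical value lies in $I_s$, except within $O(\eta)$ of its endpoints.

Let $c=\sum w_ix_i$ be a critical point with value $R$, where $R^2\in I_s$ and $w$ is a probability vector supported on the nearest points. Put
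$$\bar y=\sum w_iy_i,\quad v=\sum w_i|y_i-\bar y|^2,\quad Q=\sum w_i^2,\quad h=\mathrm{dist}(\bar y,\mathcal M).$$
Since $w_iR=|\sum_{l\ne i}w_l(x_l-c)|\le(1-w_i)R$, every weight is at most $1/2$. Hence $Q\le1/2$.

We have $R^2\le9/8$, so by (5.1) the $y_i$ in the support of $w$ are within distance $3$ of each other. Now use the identity
$$|c-x_j|^2=\sum_iw_i|x_i-x_j|^2-\tfrac12\sum_{i,l}w_iw_l|x_i-x_l|^2 .$$
For every $j$ with $|y_j-\bar y|\le4$, it gives
$$|c-x_j|^2=|\bar y-y_j|^2+s^2(1+Q-2w_j)+O(\eta).$$
Averaging against $w$, and separately choosing $y_j$ nearest to $\bar y$, yields
$$R^2=v+s^2(1-Q)+O(\eta),\qquad R^2\le h^2+s^2(1+Q)+O(\eta).\tag{5.2}$$

If $h\ge1$, then $v\ge h^2\ge1$. If $h<1$, apply (R1) at the point of $\mathcal M$ nearest to $\bar y$ and average against $w$. This gives $h\le(v+h^2)/2$, that is, $v\ge2h-h^2$. In that case (5.2) implies $2h(1-h)\le s^2+O(\eta)$.

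Let $h_\pm=(1\pm\sqrt{1-2s^2})/2$ be the roots of $2h(1-h)=s^2$. There are two possibilities.

- If $h\le h_-+O(\eta)$, then $R^2\le h_-^2+\frac32s^2+O(\eta)$.
- If $h\ge h_+-O(\eta)$, then $v\ge2h_+-h_+^2-O(\eta)=h_+^2+s^2-O(\eta)$. Hence $R^2\ge h_+^2+\frac32s^2-O(\eta)$.

The numbers $h_\pm^2+\frac32s^2$ are the endpoints of $I_s$, so the claim follows. The estimates are uniform over all smaller values of $s$.

It remains to identify the homotopy type. For $\theta\in[0,1]$, set
$$x_i^\theta=(\sqrt{1-\theta}\,y_i,\sqrt\theta\,x_i),\qquad r_\theta^2=\tfrac12+\theta s^2,\qquad \mathcal U_\theta(\cdot)=\mathcal U(\{x_i^\theta\},\cdot).$$
These points satisfy (5.1) with $\theta s^2$ in place of $s^2$. So for small $\eta$ there is $\kappa>0$, independent of $\theta$, such that their distance function has no critical value within $\kappa$ of $r_\theta$. For $\theta'$ close to $\theta$,
$$\mathcal U_\theta(r_\theta-\kappa/2)\subset\mathcal U_{\theta'}(r_\theta-\kappa/4)\subset\mathcal U_\theta(r_\theta)\subset\mathcal U_{\theta'}(r_\theta+\kappa/4).$$
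Both composites of two consecutive inclusions are homotopy equivalences, and therefore so is the middle inclusion. Thus the homotopy type of $\mathcal U_\theta(r_\theta)$ is constant in $\theta$. At $\theta=0$ it is that of $\mathcal M$, by (R3). Finally, at $\theta=1$ there is no critical value between $r_1$ and $r$. ∎

### 5.2 The Low-Noise Range

*Proof of Theorem 4.1.* By (A.1) and a union bound,
$$\max_{i\ne j}\big|\,|X_i-X_j|^2-|Z_i-Z_j|^2-2s^2\big|\to0\quad\text{in probability}.\tag{5.3}$$
The $Z_i$ become arbitrarily dense in $\mathcal M$, so Lemma 5.1 proves part 1.

For part 2, combine (2.1) and (5.3). Uniformly over all subsets of the sample, the squared radius of the smallest enclosing ball is
$$\max_w\Big\{\sum w_i\big|Z_i-\textstyle\sum_l w_lZ_l\big|^2+s^2\big(1-\sum w_i^2\big)\Big\}+o(1).$$
For a pair with $|Z_i-Z_j|=2a$, this equals $a^2+s^2/2+o(1)$.

Suppose that the pair lies on one sphere. Its midpoint is at distance $h$ from $\mathcal M$, where $a^2=2h-h^2$. Add any third point, and use the weights $(\frac{1-u}2,\frac{1-u}2,u)$. The expression in braces is then at least
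$$a^2+\tfrac12s^2+u\big(s^2-2h(1-h)\big)-u^2\big(h^2+\tfrac32s^2\big).$$
Since $s^2>1/2\ge 2h(1-h)$, a suitable choice of $u$ makes this at least $a^2+s^2/2+\kappa$, for some $\kappa=\kappa(s)\in(0,1)$.

With probability tending to one, the following three statements therefore hold for all $r$ simultaneously.

- *If $r^2\le s^2/2+\kappa/2$, then $\beta_m=0$.* Every triple contains two points on the same sphere, so the Čech complex is a graph.
- *If $s^2/2+\kappa/2\le r^2\le1+s^2/2+\kappa/2$, then $\beta_1>0$.* By the law of large numbers, applied to finitely many intervals, at least $cn^2$ pairs on one sphere have $a^2+s^2/2\in[r^2-3\kappa/4,\,r^2-\kappa/4]$. These are edges contained in no triangle, so $\beta_1\ge cn^2-n$.
- *If $r^2\ge1+s^2/2+\kappa/2$, then $\beta_0=1$.* Nearby points on each sphere are joined, and so is a pair across the gap, with $a$ close to $1$.

Since $\mathcal M$ has $\beta_m=2$, $\beta_1=0$ and $\beta_0=2$, no radius works. ∎

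### 5.3 The Moderate-Noise Range

#### The estimator

Fix small absolute constants $\delta\le10^{-3}$ and $R_0\le1$, to be specified at the end. Put $\epsilon=R_0/1000$ and $R_j=R_0(0.98)^{-j}$.

Let $p_1,\dots,p_K$ be a maximal $\epsilon$-separated subset of $\mathcal M$. These points are used only in the analysis. By (R2), each ball $B_{\epsilon/2}(p_l)$ has probability at least $a/V$, where $a=a(m)>0$. In particular $K\le V/a$. Set
$$t=\lfloor an/(2V)\rfloor,\qquad n_0=\lceil2V\ell/a\rceil,\qquad \gamma=\ell+\sqrt{D\ell/t}.$$
We call the indices $i\le n_0$ *probes*.

Assume that $n\ge CV\ell(1+\sigma^4D)$ and $\sigma^2\ell\le c$. Taking $C$ large and $c$ small makes $\sigma^2\gamma$ as small as we wish. By Chernoff's bound, with probability $1-O(1/V)$,
$$\text{every }B_\epsilon(p_l)\text{ contains at least }t\text{ of the }Z_i,\text{ including a probe}.\tag{5.4}$$
We condition on points $Z_i=z_i$ satisfying (5.4).

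**Splitting the noise.** View $X_i$ as the value at time $1$ of a Brownian motion with drift $z_i$ and covariance $\sigma^2I_D$. Given its endpoint, the path is a Brownian bridge whose law does not involve $z_i$. The estimator can therefore simulate it. Increments over disjoint intervals of lengths $w$, divided by $w$, are independent $N(z_i,\sigma^2I_D/w)$ vectors.

Use one interval of length $1/2$, and two of length $(0.98)^j/200$ for each $j\ge0$. These lengths sum to $1$. We obtain a copy $Y^*$ of the sample, and for each stage $j$ two further copies
$$Y_i=z_i+\sigma_j\xi_i,\qquad Y'_i=z_i+\sigma_j\xi'_i,\qquad \sigma_j^2=200(0.98)^{-j}\sigma^2 .$$
From now on $\xi_i,\xi_i'$ denote the standard Gaussian vectors of the current stage. They are independent of those of all other stages.

**Statistics.** A bar with a subscript denotes the average over an index set. For index sets $A,B$, define
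$$\hat d(A,B)=\langle\bar Y_A-\bar Y_B,\ \bar Y'_A-\bar Y'_B\rangle ,$$
writing $i$ for $\{i\}$. A *group* is a set of $t$ indices, and a *list* is a nonempty family of groups. Given a list $L$, the *gain* of a group $S$ is
$$G(S)=\frac1t\sum_{i\in S}\Big(\min_{A\in L}\hat d(i,A)-\hat d(i,S)\Big).$$

**Procedure.** Let $J$ be the least $j\ge0$ with $R_j\ge\mathrm{diam}(Y^*)+1$. Start with a list containing one arbitrary group. For $j=J,\dots,1$, put $R=R_j$ and use the copies of stage $j$ to replace the current list $L$ by the union of two families:

- (a) for each probe $i$, one group $A\in L$ minimizing $\hat d(i,A)$;
- (b) a maximal family of groups $S$ with $G(S)\ge0.9R^2$, any two of which satisfy $\hat d(S,S')\ge0.49R^2$.

For the final list, use the copies of stage $0$ to choose points $x_A\in\mathbb R^D$ such that
$$\big|\hat d(A,B)-|x_A-x_B|^2\big|\le\delta\big(|x_A-x_B|^2+R_0^2\big)\qquad\text{for all }A,B\in L.\tag{5.5}$$
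Output the Čech complex of $\{x_A\}$ at radius $1/\sqrt2$. If no such points exist, output a single vertex.

#### Control of the noise

Write $\mathrm{var}(S)=t^{-1}\sum_{i\in S}|z_i-\bar z_S|^2$ and $b_i=\sigma_j^2\langle\xi_i,\xi_i'\rangle$. The numbers $b_i$ can be very large. They cancel in both (a) and (b).

**Lemma 5.2.** *Fix a stage $j$, put $R=R_j$, and fix a list $L$ with $|L|\le V^2$. With probability at least $1-Ce^{-j}/V$, the following hold.*

**(E1)** *For all groups $A,B$,*
$$\big|\hat d(A,B)-|\bar z_A-\bar z_B|^2\big|\le\delta\big(|\bar z_A-\bar z_B|^2+R^2\big).$$

**(E2)** *For all groups $S$,*
$$\Big|\frac1t\sum_{i\in S}\big(\hat d(i,S)-b_i\big)-\mathrm{var}(S)\Big|\le\delta\big(\mathrm{var}(S)+R^2\big).$$

**(E3)** *There are numbers $e_i\ge0$ such that, for all $i\le n$ and $A\in L$,*
$$\big|\hat d(i,A)-b_i-|z_i-\bar z_A|^2\big|\le\delta\big(|z_i-\bar z_A|^2+e_i\big).$$
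*Moreover, $e_i\le R^2$ for every probe, and $\bar e_S\le R^2$ for every group $S$.*

*Proof.* Since $\sigma_j^2(1+j)/R_j^2\le C\sigma^2/R_0^2$, we may assume that
$$\sigma_j^2\gamma(1+j)\le c'\delta^2R^2\tag{5.6}$$
for as small a constant $c'$ as we need. For $V\ge V_0$, the number of groups is at most $(en/t)^t\le e^{2t\ell}$.

For (E1), put $\Delta=\bar z_A-\bar z_B$. The error has the distribution of
$$\sigma_j\kappa\langle\Delta,g+g'\rangle+\sigma_j^2\kappa^2\langle g,g'\rangle ,$$
where $\kappa^2\le2/t$ and $g,g'$ are independent standard Gaussian vectors. Apply (A.1) with $x=10t\ell(1+j)$, and take a union bound over all pairs of groups. The error is then at most
$$C\sigma_j|\Delta|\sqrt{\ell(1+j)}+C\sigma_j^2\gamma(1+j)\ \le\ \delta|\Delta|^2+C\sigma_j^2\gamma(1+j)/\delta .$$
Together with (5.6), this gives (E1).

The error in (E2) equals
$$\frac{\sigma_j}t\sum_{i\in S}\langle z_i-\bar z_S,\xi_i+\xi_i'\rangle-\sigma_j^2\langle\bar\xi_S,\bar\xi'_S\rangle .$$
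Its first term is Gaussian with variance $2\sigma_j^2\mathrm{var}(S)/t$, so the same argument applies.

The error in (E3) equals
$$\sigma_j\langle z_i-\bar z_A,\ \xi_i+\xi'_i-\bar\xi_A-\bar\xi'_A\rangle+\sigma_j^2\big(\langle\bar\xi_A,\bar\xi'_A\rangle-\langle\xi_i,\bar\xi'_A\rangle-\langle\bar\xi_A,\xi'_i\rangle\big).$$
The first term is Gaussian with variance at most $4\sigma_j^2|z_i-\bar z_A|^2$. Each of the other three inner products is distributed as $\langle g,g'\rangle$ times a factor at most $t^{-1/2}$. By (A.1), with probability at least $1-8e^{-x}$ the error is at most
$$\delta|z_i-\bar z_A|^2+C\sigma_j^2\gamma\,\delta^{-1}(1+x/\ell).$$

Let $W_i$ be the least $x\ge0$ for which this bound holds for every $A\in L$. Then $\mathbb P(W_i>x)\le8V^2e^{-x}$, and hence $\mathbb Ee^{W_i/2}\le CV$. By Markov's inequality, with probability at least $1-Ce^{-j}/V$,
$$\sum_{i\le n}e^{W_i/2}\le nV^2e^j,\qquad\sum_{i\le n_0}e^{W_i/2}\le n_0V^2e^j .$$
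The second bound gives $W_i\le C(\ell+j)$ for every probe. The first, by Jensen's inequality, gives
$$\bar W_S\le2\log(nV^2e^j/t)\le C(\ell+j)$$
for every group. Take $e_i=C\sigma_j^2\gamma\,\delta^{-2}(1+W_i/\ell)$ and use (5.6). ∎

#### Refinement of the list

Call a list *$R$-accurate* if it has at most $V^2$ members, every point of $\mathcal M$ is within $R$ of one of its centers $\bar z_A$, and every center is within $2R$ of $\mathcal M$.

**Lemma 5.3.** *Let $R=R_j$ with $j\ge1$. If $L$ is $R$-accurate and (E1)–(E3) hold, then the updated list is $0.98R$-accurate.*

*Proof.* Let $\rho(x)$ be the distance from $x$ to the centers of $L$, so that $\rho\le R$ on $\mathcal M$. By (E3),
$$\big|\min_{A\in L}\hat d(i,A)-b_i-\rho(z_i)^2\big|\le\delta(R^2+e_i).$$
Combining this with (E2), every group $S$ satisfies
$$\Big|G(S)-\frac1t\sum_{i\in S}\rho(z_i)^2+\mathrm{var}(S)\Big|\le3\delta R^2+\delta\,\mathrm{var}(S).\tag{5.7}$$

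*Size and proximity.* If $G(S)\ge0.9R^2$, then (5.7) gives $\mathrm{var}(S)\le R^2/9$. So $\bar z_S$ is within $R/3$ of $\mathcal M$, and within $R/3+\epsilon$ of some $p_l$. By (E1), the centers selected in (b) are at least $0.69R>2(R/3+\epsilon)$ apart. There are therefore at most $K$ of them, and the new list has at most $n_0+K\le V^2$ members.

By (E3), the group $A$ selected by a probe $i$ satisfies
$$(1-\delta)|z_i-\bar z_A|^2\le(1+\delta)\rho(z_i)^2+2\delta R^2.\tag{5.8}$$
Hence all new centers are within $1.01R\le2(0.98R)$ of $\mathcal M$.

*Coverage.* Let $x\in\mathcal M$, and choose $p_l$ within $\epsilon$ of $x$.

Suppose first that $\rho(x)<0.96R$. By (5.4) there is a probe $i$ with $|z_i-x|\le2\epsilon$, and so $\rho(z_i)\le0.962R$. By (5.8), the center selected by this probe is within $0.97R$ of $x$.

Suppose next that $\rho(x)\ge0.96R$. By (5.4) there is a group $S$ whose points all lie in $B_\epsilon(p_l)$. Then $\mathrm{var}(S)\le\epsilon^2$, and $\rho(z_i)\ge0.958R$ for $i\in S$. By (5.7), $G(S)\ge0.91R^2$. By maximality, some $S'$ selected in (b) has $\hat d(S,S')<0.49R^2$. By (E1), $|\bar z_S-\bar z_{S'}|\le0.71R$. Thus $\bar z_{S'}$ is within $0.72R$ of $x$. ∎

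*Proof of the upper bound in Theorem 4.2.* Consider a farthest pair among the $z_i$. Its distance is at least $\mathrm{diam}(\mathcal M)-4\epsilon$, by (5.4). The noise in $Y^*$ shortens this distance by at most the absolute value of an $N(0,4\sigma^2)$ variable. Since $\sigma^2\ell\le c$, we have $R_J\ge\mathrm{diam}(\mathcal M)$ with probability at least $1-1/V$. On this event the initial list is $R_J$-accurate.

The list entering stage $j$ is independent of the noise of that stage. We may therefore apply Lemmas 5.2 and 5.3 successively. The failure probabilities sum to $O(1/V)$, whatever the value of $J$. Outside this exceptional event, the final list is $R_0$-accurate and (E1) holds at stage $0$.

In particular, the true centers solve (5.5). Let $\{x_A\}$ be any solution, and let $y_A\in\mathcal M$ be nearest to $\bar z_A$. The $y_A$ are $3R_0$-dense in $\mathcal M$. Comparing (5.5) with (E1), and using $|y_A-\bar z_A|\le2R_0$, gives
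$$\big|\,|x_A-x_B|^2-|y_A-y_B|^2\big|\le C(\delta+R_0)\big(1+|y_A-y_B|^2\big),$$
with an absolute constant $C$. Choose $\delta$ and $R_0$ so small that Lemma 5.1 applies with $s=0$ and $r=1/\sqrt2$. The output is then homotopy equivalent to $\mathcal M$. ∎

#### The lower bound

Let $\mathbb S\subset\mathbb R^{m+1}$ be the unit sphere, and let $s_m$ be its volume. If the points of a finite set $T$ are at least $2$ apart, then $\mathbb S\times T$ has reach at least $1$.

*Proof of the lower bound in Theorem 4.2.* An estimator with error probability at most $1/4$ forces total variation distance at least $1/2$ between any two mixtures of models with different values of $\beta_0$. Failure at one sample size implies failure at all smaller ones.

*The case $\sigma^4D\le1$.* We use the argument of [2]. Take $K=\lfloor V/s_m\rfloor$ well separated unit spheres with the uniform density. Compare this model with the mixture obtained by deleting one sphere at random. Without noise, the likelihood ratio is
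$$\frac1K\Big(\frac K{K-1}\Big)^n\,\#\{\text{spheres containing no sample point}\}.$$
Its second moment is at most $1+K^{-1}e^{n/(K-1)}$. For $n\le\frac12(K-1)\log K$, the total variation distance is thus at most $K^{-1/4}$. Adding noise cannot increase it, so $n^*\ge cV\ell$.

*The case $\sigma^4D>1$.* Put $D'=D-m-1\ge D/2$ and $p=2s_m/V$. Here $D\ge\sigma^{-4}$ is large.

Let $\mathbb P_0$ be the law of the data for the uniform density on $\mathbb S\times\{0\}$. To define $\mathbb P_1$, draw $u\sim N(0,16I_{D'}/D')$. Then sample from $\mathbb S\times\{0,u,-u\}$, giving the three spheres masses $1-p$, $p/2$ and $p/2$. With probability at least $0.99$ we have $|u|\ge2$, in which case this model belongs to $\mathfrak M(1,V)$. It suffices to show that $d_{TV}(\mathbb P_0,\mathbb P_1)\le0.1$ for $n=\lfloor c_1V\ell\sigma^4D\rfloor$, where $c_1$ is a small constant.

The first $m+1$ coordinates have the same law in both models and are independent of the others. The remaining coordinates of $X_i$ are $\theta_iu+\sigma\xi_i$. Under $\mathbb P_0$ we have $\theta_i=0$. Under $\mathbb P_1$ the $\theta_i\in\{0,\pm1\}$ are independent and symmetric, with $\mathbb P(\theta_i\ne0)=p$.

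Condition $\theta$ on the event $B=\{|\theta|^2\le H\}$, where $H=2pn$. This changes $\mathbb P_1$ by at most $1/(pn)$ in total variation, which is small for $V\ge V_0$. Let $(\theta',u')$ be an independent copy of $(\theta,u)$, and put
$$W=\langle\theta,\theta'\rangle,\qquad\alpha=\frac{16}{\sigma^2D'},\qquad\lambda=D'\alpha^2 .$$
On $B\times B$ we have $|W|\le H$. Moreover, $\alpha H\le Cc_1\sigma^2\ell\le1/2$ and $\lambda H\le Cc_1\ell$. By (A.2), the conditioned model satisfies
$$1+\chi^2=\mathbb E\big[(1-\alpha^2W^2)^{-D'/2}\,\big|\,B\times B\big]\le\mathbb P(B)^{-2}\,\mathbb E\big[e^{\lambda W^2};\,|W|\le H\big].$$

Before conditioning, $W$ is a sum of $n$ independent symmetric variables with values in $\{0,\pm1\}$, each nonzero with probability $p^2$. For $0<w\le H$, take $\kappa=200\lambda w$. If $c_1$ is small, then $\kappa\le200\lambda H\le\frac12\log(1/p)$. Consequently
$$np^2(\cosh\kappa-1)\le\tfrac12np^2\kappa^2e^\kappa=\kappa w\cdot50\lambda Hpe^\kappa\le\tfrac12\kappa w .$$
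Chernoff's bound now gives $\mathbb P(|W|\ge w)\le2e^{-100\lambda w^2}$. Integrating, we obtain $\mathbb E[e^{\lambda W^2};|W|\le H]\le1+2/99$. For $V\ge V_0$ it follows that $\chi^2\le0.03$, and hence $d_{TV}(\mathbb P_0,\mathbb P_1)\le0.1$. ∎

*Proof of Proposition 4.3.* Keep the notation above, without conditioning on $B$, and let $k\le c\sigma^4D$ be the degree. By (A.2), the projection of the centered likelihood ratio onto polynomials of degree at most $k$ has squared norm
$$\sum_{1\le i\le k/2}\frac{\frac{D'}2(\frac{D'}2+1)\cdots(\frac{D'}2+i-1)}{i!}\,\alpha^{2i}\,\mathbb EW^{2i}\ \le\sum_{1\le i\le k/2}\frac{\lambda^i\,\mathbb EW^{2i}}{i!},$$
where we used $k\le D'$. Bernstein's inequality gives $\mathbb EW^{2i}\le(Cinp^2)^i+(Ci)^{2i}$. The sum is therefore at most
$$\sum_{i\ge1}\big[(C\lambda np^2)^i+(C\lambda k)^i\big].$$
Under the hypotheses, $\lambda np^2$ and $\lambda k$ are both $O(c)$, so this is at most $1$ for small $c$. The Cauchy–Schwarz inequality completes the proof. ∎

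### 5.4 The High-Noise Range

*Proof of Theorem 4.4.* Let $d$ be the largest even integer with $2^{d/2}\le V/s_m$. For $V\ge V_0$ we have $2\ell\le d\le4\ell$.

Choose subspaces $\mathcal C_0\subset\mathcal C_1\subset\mathbb F_2^d$ of dimensions $d/2-1$ and $d/2$, such that all nonzero words of $\mathcal C_1$ and of $\mathcal C_0^\perp$ have weight at least $d/10$. A uniformly random pair has this property with probability tending to one. Indeed, there are at most $2^{0.47d}$ words of smaller weight, and each nonzero word belongs to either space with probability $O(2^{-d/2})$.

Put $b=\sqrt{10/d}$, and define
$$\mathcal M_i=\mathbb S\times\{b\,((-1)^{x_1},\dots,(-1)^{x_d}):x\in\mathcal C_i\},\qquad i=0,1 .$$
Distinct points of the second factor are at least $2$ apart. With their uniform densities, both manifolds therefore belong to $\mathfrak M(1,V)$. Their numbers of components differ.

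Only the $d$ code coordinates carry information. Let $\nu_i$ be their law for one observation from $\mathcal M_i$, and let $\nu$ be the corresponding law with $\mathbb F_2^d$ in place of $\mathcal C_i$. Then
$$\frac{d\nu_i}{d\nu}(y)=\mathbb E_{x\in\mathcal C_i}\prod_{j=1}^d\Big(1+(-1)^{x_j}\tanh\frac{by_j}{\sigma^2}\Big)=\sum_{v\in\mathcal C_i^\perp}\ \prod_{j:\,v_j=1}\tanh\frac{by_j}{\sigma^2}.$$
Under $\nu$ the coordinates are independent and symmetric, so the summands are orthogonal. Since $b^2/\sigma^2\le5/A\le1$,
$$\mathbb E_\nu\tanh^2(by_j/\sigma^2)\le b^2/\sigma^2+b^4/\sigma^4\le10/A .$$
As $\mathcal C_1^\perp\subset\mathcal C_0^\perp$, for $A\ge10^9$ and $i=0,1$ we get
$$\chi^2(\nu_i,\nu)\le2^d(10/A)^{d/10}\le A^{-d/20}\le V^{-(\log A)/10}.$$
If $n\le V^{(\log A)/10}/100$, then (A.3) shows that the two laws of the sample are within total variation distance $2/\sqrt{200}<1/2$. No estimator can then determine $\beta_0$ with probability $3/4$ in both models. ∎

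## Appendix A. Gaussian Tails and Likelihood Ratios

Let $g$ be a standard normal variable, and let $\xi,\xi'$ be independent standard Gaussian vectors in $\mathbb R^D$. For $x>0$, each of the events
$$|g|>\sqrt{2x},\qquad|\langle\xi,\xi'\rangle|>\sqrt{2Dx}+x,\qquad\big|\,|\xi|^2-D\big|>2\sqrt{Dx}+2x\tag{A.1}$$
has probability at most $2e^{-x}$. These are the usual Chernoff bounds.

Let $\mathbb P_0$ be the law of $\sigma\xi$, and let $\mathbb P_1$ be the law of $\mu+\sigma\xi$, where $\mu$ is random and independent of $\xi$. If $\mu'$ is an independent copy of $\mu$, then
$$1+\chi^2(\mathbb P_1,\mathbb P_0)=\mathbb E\,e^{\langle\mu,\mu'\rangle/\sigma^2}.\tag{A.2}$$
Truncating the exponential series after degree $k$ gives the squared $L^2(\mathbb P_0)$ norm of the projection of $d\mathbb P_1/d\mathbb P_0$ onto polynomials of degree at most $k$ [14].

Finally, for any two probability measures $P,Q$,
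$$d_{TV}(P,Q)\le\tfrac12\sqrt{\chi^2(P,Q)},\qquad d_{TV}(P^{\otimes n},Q^{\otimes n})\le\sqrt{n\chi^2(P,Q)/2}.\tag{A.3}$$

## References

[1] S. Balakrishnan, A. Rinaldo, D. Sheehy, A. Singh and L. Wasserman. Minimax rates for homology inference. *AISTATS*, 2012.

[2] S. Balakrishnan, A. Rinaldo, A. Singh and L. Wasserman. Tight lower bounds for homology inference. Preprint, 2013.

[3] J. Banks, C. Moore, R. Vershynin, N. Verzelen and J. Xu. Information-theoretic bounds and phase transitions in clustering, sparse PCA, and submatrix localization. *IEEE Trans. Inform. Theory*, 2018.

[4] O. Bobrowski. Homological connectivity in random Čech complexes. *Probab. Theory Related Fields*, 2022.

[5] O. Bobrowski and S. Mukherjee. The topology of probability distributions on manifolds. *Probab. Theory Related Fields*, 2015. arXiv:1307.1123.

[6] F. Chazal and A. Lieutier. Weak feature size and persistent homology: computing homology of solids in $\mathbb R^n$ from noisy data samples. *Symposium on Computational Geometry*, 2005.

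[7] S. Damrich, P. Berens and D. Kobak. Persistent homology for high-dimensional data based on spectral methods. *NeurIPS*, 2024.

[8] B. Even, C. Giraud and N. Verzelen. Computation-information gap in high-dimensional clustering. *COLT*, 2024.

[9] H. Federer. Curvature measures. *Trans. Amer. Math. Soc.*, 1959.

[10] C. Fefferman, S. Ivanov, M. Lassas and H. Narayanan. Fitting a manifold of large reach to noisy data. Preprint, 2019.

[11] C. Fefferman, S. Ivanov, M. Lassas and H. Narayanan. Fitting a manifold to data in the presence of large noise. Preprint, 2023.

[12] K. Grove. Critical point theory for distance functions. *Proc. Sympos. Pure Math.* 54, 1993.

[13] Y. Hiraoka, Y. Imoto, S. Kanazawa and E. Liu. Curse of dimensionality on persistence diagrams. Preprint, 2024.

[14] D. Kunisky, A. S. Wein and A. S. Bandeira. Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio. Preprint, 2019.

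[15] J. Leiner, B. Duan, L. Wasserman and A. Ramdas. Data fission: splitting a single data point. *J. Amer. Statist. Assoc.*, 2025.

[16] P. Niyogi, S. Smale and S. Weinberger. Finding the homology of submanifolds with high confidence from random samples. *Discrete Comput. Geom.*, 2008.

[17] P. Niyogi, S. Smale and S. Weinberger. A topological view of unsupervised learning from noisy data. *SIAM J. Comput.*, 2011.

[18] O. Regev and A. Vijayaraghavan. On learning mixtures of well-separated Gaussians. *FOCS*, 2017.
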